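\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\w}{\omega}
\newcommand{\sm}{\setminus}
\newcommand{\sbst}{\subseteq}
\newcommand{\rest}{\restriction}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\covM}{\operatorname{cov}(\mathcal M)}
\newcommand{\nonM}{\operatorname{non}(\mathcal M)}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fn}{\operatorname{Fn}}
\newcommand{\Ev}{\mathrm{Even}}
\newcommand{\NCF}{\mathbf{NCF}}
\newcommand{\Dfin}{\mathfrak D_{\mathrm{fin}}}
\newcommand{\sone}{{\sf S}_1}
\newcommand{\sfin}{{\sf S}_{fin}}
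\newcommand{\ufin}{{\sf U}_{fin}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}\ }

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title[Near coherence with a large ultrafilter number]
{Additivity and near coherence of filters with a large ultrafilter number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Near Coherence of Filters does not imply that some ultrafilter is generated by $\aleph_1$ sets. For every regular uncountable $\kappa$, it is consistent with $\covM=\fu=\kappa$ and $\fd=\fc=\kappa^+$. Consequently, the additivity of $\ufin(\Gamma,\Omega)$ and $\sfin(\Gamma,\Omega)$ puts no bound on $\covM$.
\end{abstract}

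\maketitle

\section{Introduction}

In \cite{BST} Bartoszy\'nski, Shelah and Tsaban showed that the additivity of the Scheepers property $\ufin(\Gamma,\Omega)$, a problem from \cite{JMSS}, is independent of ZFC. Additivity fails when $\covM=\fc$, and it follows from Blass' principle of Near Coherence of Filters ($\NCF$). Indeed, $\NCF$ is equivalent to the combinatorial form of additivity.

The published models of $\NCF$ known to us \cite{BS87,BS89,B89,MS} are countable support iterations of length $\w_2$. All of them satisfy $\covM=\fu=\aleph_1$ and $\fc=\aleph_2$. The ccc method of Blass and Shelah \cite{BSu} gives arbitrary regular values $\fu<\fd$, but Mildenberger \cite{Mi} proved that its models have infinitely many near coherence classes. This leaves the question whether $\NCF$ requires an ultrafilter generated by $\aleph_1$ sets.

We prove that it does not: under $\NCF$, the cardinals $\covM$ and $\fu$ can take any regular uncountable value (Theorem \ref{main}). In our models $\fc$ is the successor of $\covM$, so the hypothesis of the negative result of \cite{BST} fails by just one cardinal. The main forcing is ccc, and its conditions are the open sets of a topology on a set of finitely supported functions.

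\section{Preliminaries}

Let $X$ be a set of reals. Covers are countable and open. A cover $\cU$ is an \emph{$\w$-cover} if $X\notin\cU$ and every finite subset of $X$ lies in a member of $\cU$. It is a \emph{$\gamma$-cover} if it is infinite and every point lies in all but finitely many of its members. We use two properties of $X$.
\begin{itemize}
\item[] $\sfin(\Gamma,\Omega)$: Given $\gamma$-covers $\cU_n$, $n\in\w$, one can choose finite $\cF_n\sbst\cU_n$ so that $\bigcup_n\cF_n$ is an $\w$-cover.
\item[] $\ufin(\Gamma,\Omega)$: Given $\gamma$-covers $\cU_n$, $n\in\w$, without finite subcovers, one can choose finite $\cF_n\sbst\cU_n$ so that $\{\bigcup\cF_n:n\in\w\}$ is an $\w$-cover.
\end{itemize}
The first implies the second \cite{JMSS}. Ultrafilters are nonprincipal and on $\w$. For the cardinal characteristics, and the inequality $\covM\le\fu$, see \cite{Bh}.

\begin{definition}
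Ultrafilters $\cU,\cV$ are \emph{nearly coherent} if $h(\cU)=h(\cV)$ for some finite-to-one $h\in\w^\w$. $\NCF$ says that all ultrafilters are nearly coherent. We write $f\le_\cV g$ for $\{n:f(n)\le g(n)\}\in\cV$. The class $\Dfin$ consists of the families of non-decreasing functions in $\w^\w$ whose finite maxima do not form a dominating family.
\end{definition}

\begin{theorem}\label{known}
\
\begin{enumerate}
\item \cite{B86} Near coherence is an equivalence relation.
\item \cite{BST} $\NCF$ holds if, and only if, $\Dfin$ is closed under finite unions.
\item \cite{B86} Under $\NCF$, $\fu<\fd$, and for every ultrafilter $\cV$, every set of fewer than $\fd$ functions is $\le_\cV$-bounded.
\item \cite[Proposition 5.1]{KSZ} Assume $\NCF$. If $X$ satisfies $\ufin(\Gamma,\Omega)$, $\cV$ is an ultrafilter, and $\cU_n$, $n\in\w$, are covers of $X$, then there are finite $\cF_n\sbst\cU_n$ such that $\{n:x\in\bigcup\cF_n\}\in\cV$ for all $x\in X$.
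\end{enumerate}
\end{theorem}

We also need a variant of Todorcevic's function $\rho$ \cite{To}. Let $\kappa$ be regular and uncountable, let $\lambda=\kappa^+$, and fix a $\square_\kappa$-sequence. Thus for limit $\zeta<\lambda$, $C_\zeta$ is a club in $\zeta$ of order type at most $\kappa$, and $C_\xi=C_\zeta\cap\xi$ for every limit point $\xi$ of $C_\zeta$. Put $C_{\xi+1}=\{\xi\}$.

\begin{definition}
Define $\rho(\eta,\zeta)<\kappa$ for $\eta\le\zeta<\lambda$ by recursion on $\zeta$. Put $\rho(\zeta,\zeta)=0$. For $\xi\in C_\zeta$, let $\nu_\zeta(\xi)$ be the supremum of $\otp(C_\zeta\cap\xi)$ and of all $\rho(\xi_1,\xi_2)$ with $\xi_1<\xi_2$ in $C_\zeta\cap(\xi+1)$. For $\eta<\zeta$, put
$$\rho(\eta,\zeta)=\max\{\rho(\eta,\xi),\nu_\zeta(\xi)\},\quad\text{where }\xi=\min(C_\zeta\sm\eta).$$
Let $P_\alpha(\zeta)=\{\eta\le\zeta:\rho(\eta,\zeta)\le\alpha\}$. For limit $\zeta$, let $\ell(\zeta)=\sup_{\xi\in C_\zeta}\nu_\zeta(\xi)$.
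\end{definition}

If $\cf\zeta=\w$, then $\ell(\zeta)<\kappa$.

\begin{lemma}\label{rho}
Let $\alpha<\kappa$ and $\zeta<\lambda$.
\begin{enumerate}
\item $|P_\alpha(\zeta)|<\kappa$, and $P_\alpha(\eta)=P_\alpha(\zeta)\cap(\eta+1)$ for all $\eta\in P_\alpha(\zeta)$.
\item If $\xi$ is a limit point of $C_\zeta$, then $\rho(\xi,\zeta)=\ell(\xi)$.
\item If $\xi\le\zeta$ is a limit ordinal, there are $\xi'<\xi$ and $\nu<\kappa$ such that $\rho(\xi,\zeta)\le\max\{\ell(\xi),\nu\}$, and $\rho(\eta,\zeta)=\max\{\rho(\eta,\xi),\nu\}$ whenever $\xi'<\eta<\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Use induction on $\zeta$. The set $Y=\{\xi\in C_\zeta:\nu_\zeta(\xi)\le\alpha\}$ is an initial segment of $C_\zeta$ of size $<\kappa$. For $\xi_1<\xi_2$ in $Y$ we have $\xi_1\in P_\alpha(\xi_2)$, so $P_\alpha(\xi_1)=P_\alpha(\xi_2)\cap(\xi_1+1)$. Hence $P_\alpha(\zeta)\cap\zeta$ is the union of the sets $P_\alpha(\xi)$, $\xi\in Y$, and each of them is an initial segment of it. Both assertions follow.

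(2) Since $C_\xi=C_\zeta\cap\xi$, the functions $\nu_\zeta$ and $\nu_\xi$ agree on $C_\xi$, and $\rho(\xi_1,\xi)=\nu_\xi(\xi_1)$ for $\xi_1\in C_\xi$. Thus $\rho(\xi,\zeta)=\nu_\zeta(\xi)=\ell(\xi)$. We also get $\rho(\eta,\zeta)=\rho(\eta,\xi)$ for all $\eta<\xi$.

(3) If $\xi=\zeta$ or $\xi$ is a limit point of $C_\zeta$, take $\nu=0$. Otherwise let $\zeta'=\min(C_\zeta\sm\xi)$. For $\sup(C_\zeta\cap\xi)<\eta\le\xi$ we have $\rho(\eta,\zeta)=\max\{\rho(\eta,\zeta'),\nu_\zeta(\zeta')\}$, and induction on $\zeta$ applies.
\end{proof}

\section{Positive results}

The consistency of the additivity of $\sfin(\Gamma,\Omega)$ was left open in \cite{BST}. It follows from Zdomskyy's theorem that products of Menger sets are Menger in the Miller model \cite{Zd}. We observe that $\NCF$ alone suffices. Some hypothesis is needed for the equality below, since Peng \cite{Pe} separated the two properties under the Continuum Hypothesis.

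\begin{theorem}\label{positive}
Assume $\NCF$. Then $\ufin(\Gamma,\Omega)=\sfin(\Gamma,\Omega)$, and this property is preserved by unions of fewer than $\fd$ sets.
\end{theorem}
\begin{proof}
Let $X=\bigcup_{\alpha<\mu}X_\alpha$, where $\mu<\fd$ and each $X_\alpha$ satisfies $\ufin(\Gamma,\Omega)$. It is enough to show that $X$ satisfies $\sfin(\Gamma,\Omega)$. Let $\cU_n=\{U^n_m:m\in\w\}$ be bijectively enumerated $\gamma$-covers of $X$. We may assume that $X\notin\cU_n$.

Fix an ultrafilter $\cV$ with a base $\cB$ of size $<\fd$. For $A\in\cB$ and $n\in\w$, the sets $\bigcap_{k\le n}U^k_m$, $m\in A$, cover $X$. By Theorem \ref{known}(4), for each $\alpha$ and $A$ there is $g_{\alpha,A}\in\w^\w$ such that for all $x\in X_\alpha$,
$$\Bigl\{n:x\in\bigcap_{k\le n}U^k_m\text{ for some }m\in A\text{ with }m\le g_{\alpha,A}(n)\Bigr\}\in\cV.$$
By Theorem \ref{known}(3), some increasing $g$ is a $\le_\cV$-bound for all these functions. Put $n(m)=\min\{n:m\le g(n)\}$, and select the sets $U^{n(m)}_m$, $m\in\w$. Only finitely many are taken from each $\cU_n$. For $x\in X$, the set $\{m:x\in U^{n(m)}_m\}$ meets every $A\in\cB$, so it belongs to $\cV$. Therefore the selected sets form an $\w$-cover.
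\end{proof}

\section{Consistency results}

\begin{theorem}\label{main}
Let $\kappa$ be a regular uncountable cardinal. Assume GCH and $\square_\kappa$ (for example, $V=L$). There is a cofinality-preserving forcing extension in which $\NCF$ holds and
$$\nonM=\aleph_1,\qquad \covM=\fu=\kappa,\qquad \fd=\fc=\kappa^+.$$
\end{theorem}

We first add $\kappa$ Cohen reals and choose a P-point $\cU$. We then add reals $x_\theta$, indexed by the successor ordinals below $\lambda=\kappa^+$, while preserving $\cU$. For $\eta<\theta$, we arrange that for almost all $n$, one of $x_\eta,x_\theta$ misses $[n,f(n)]$, where $f$ is a function in the Cohen extension determined by $\rho(\eta,\theta)$. This gives $\NCF$. The main difficulty is to reconcile these requirements with the preservation of $\cU$ and with the countable chain condition.

Several ingredients have precedents. Koszmider \cite{Ko} and Irrgang \cite{Ir} built ccc forcings from $\rho$-functions and morasses. Preserving an ultrafilter with the help of reals that are generic over submodels is an idea of \cite{BSu}. Our ccc proof finds countable complete subforcings, as in the theory of semi-Cohen algebras \cite{BJZ}. The last step of the proof uses the connection between near coherence and cofinalities of ultrapowers \cite{B86,BM}.

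\begin{proof}[Proof of Theorem \ref{main}]
We divide the proof into six steps.

\step{Step 1. The ground model}
Force with sequences $\langle(a_\beta,\dot f_\beta):\beta<\delta\rangle$, $\delta<\kappa$, ordered by extension, where $a_\beta\sbst\beta$ is countable and $\dot f_\beta$ is a nice $\Fn(a_\beta\times\w,2)$-name for an element of $\w^\w$. This forcing is ${<}\kappa$-closed and has size $\kappa$. It preserves cofinalities and the equality $\kappa^{\aleph_0}=\kappa$. From now on $V$ denotes the extension. The generic sequence has two properties.
\begin{itemize}
\item[(G1)] Every countable subset of $\kappa$ is contained in $a_\beta$ for unboundedly many odd $\beta<\kappa$.
\item[(G2)] If $a\sbst\kappa$ is countable, $\dot f$ is a nice $\Fn(a\times\w,2)$-name for an element of $\w^\w$, and $T\in[\lambda]^\lambda$, then $\dot f_{\rho(\eta,\zeta)}=\dot f$ for some $\eta<\zeta$ in $T$.
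\end{itemize}
Both follow by density. For (G2), note that $T$ has a subset of size $\lambda$ in the original model, and $\rho$ is unbounded in $\kappa$ on the pairs from this subset, by Lemma \ref{rho}(1).

For $\zeta<\lambda$ and $\gamma<\kappa$, let
$$R(\zeta,\gamma)=\{\eta:\eta\in P_\alpha(\zeta)\text{ and }\otp P_\alpha(\eta)\in a_\gamma\text{ for some }\alpha\in a_\gamma\}.$$
Say that $\gamma$ is \emph{admissible for $\zeta$} if either $\cf\zeta\ne\w$, or both $\ell(\zeta)$ and $\otp P_{\ell(\zeta)}(\zeta)$ belong to $a_\gamma$.

A \emph{frame for $\theta<\lambda$} is a pair $(K,S)\in V$ of one of the forms
$$(\{\theta\},\emptyset)\quad\text{or}\quad(N\cap(\theta+1),\,N\cap\kappa).$$
Here $N$ is a countable elementary submodel of a large $H(\chi)$, containing $\theta$ and the sequences fixed so far. Given a frame and $\beta<\kappa$, put
$$T_\beta=S\cup\beta,\qquad J_\beta=K\cup\bigcup\{P_\alpha(\xi):\xi\in K,\ \alpha<\beta\}.$$
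These sequences are increasing and continuous, with unions $\kappa$ and $\theta+1$.

\begin{lemma}\label{frames}
For every frame and every $\beta<\kappa$:
\begin{enumerate}
\item If $\eta<\eta'$ are in $J_\beta$, then $\rho(\eta,\eta')\in T_\beta$.
\item If $\zeta\in J_\beta$ and $\gamma\in T_\beta$, then $a_\gamma\sbst T_\beta$ and $R(\zeta,\gamma)\sbst J_\beta$.
\item If $\zeta$ is a limit point of $J_\beta$, $\cf\zeta=\w$, and some $\gamma\in T_\beta$ is admissible for $\zeta$, then $\zeta\in J_\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\eta<\theta$, $\eta\notin K$ and $\xi=\min(K\sm\eta)$. If $\zeta\in K$ and $\zeta>\xi$, then the frame comes from a model $N$, and $\xi$ is a limit ordinal. The witnesses $\xi',\nu$ in Lemma \ref{rho}(3) can be found in $N$, and then $\xi'<\eta$. Thus
\begin{equation}\label{eqN}
\rho(\eta,\zeta)=\max\{\rho(\eta,\xi),\nu\}\quad\text{for some }\nu\in S.
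\end{equation}
In particular, $\eta\in J_\beta$ if, and only if, $\rho(\eta,\xi)<\beta$.

(1) Assume that $\gamma=\rho(\eta,\eta')\ge\beta$. Take $\zeta\in K$ with $\eta'=\zeta$ or $\rho(\eta',\zeta)<\beta$. By Lemma \ref{rho}(1), $\rho(\eta,\zeta)=\gamma$. If $\eta\in K$, then $\gamma\in S$ by elementarity. Otherwise $\rho(\eta,\xi)<\beta$ for $\xi=\min(K\sm\eta)$, so $\zeta>\xi$, and $\gamma\in S$ by \eqref{eqN}.

(2) We have $a_\gamma\sbst\gamma$, and $a_\gamma\sbst S$ when $\gamma\in S$. Let $\alpha$ witness that $\eta\in R(\zeta,\gamma)$, and take $\xi\in K$ with $\zeta=\xi$ or $\rho(\zeta,\xi)<\beta$. If $\alpha<\beta$, then $\rho(\eta,\xi)<\beta$. If $\alpha\ge\beta$, then $\gamma\in S$ and $\eta\in P_\alpha(\xi)$. Now $\eta$ is definable from $\xi$, $\alpha$ and $\otp P_\alpha(\eta)$, all of which lie in $N$. So $\eta\in K$.

(3) Assume that $\zeta\notin K$, and let $\xi=\min(K\sm\zeta)$. If $K$ is cofinal in $\zeta$, then by elementarity so is $C_\xi$, and $\rho(\zeta,\xi)=\ell(\zeta)$. If not, then $\rho(\eta,\xi)<\beta$ for cofinally many $\eta<\zeta$, and Lemma \ref{rho}(3) gives $\rho(\zeta,\xi)\le\max\{\ell(\zeta),\nu\}$ with $\nu<\beta$. In either case, $\ell(\zeta)<\beta$ implies $\zeta\in J_\beta$. If $\ell(\zeta)\ge\beta$, then $\gamma\in S$ and $\zeta\in P_{\ell(\zeta)}(\xi)$. By admissibility $\zeta\in N$, as in (2), which is a contradiction.
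\end{proof}

Let $\bC=\Fn(\kappa\times\w,2)$ add Cohen reals $c_\beta\sbst\w$, $\beta<\kappa$. For $T\sbst\kappa$ in $V$, write $W_T=V[\langle c_\beta:\beta\in T\rangle]$. Let $W=W_\kappa$, let $f_\beta\in W_{a_\beta}$ be the value of $\dot f_\beta$, and let $\Ev$ be the set of even ordinals below $\kappa$.

\begin{lemma}\label{ppoint}
In $W$ there is a P-point $\cU$ that contains $c_\beta$ for every odd $\beta$.
\end{lemma}
\begin{proof}
This is a standard construction (cf.\ \cite{Ke}). Using names, choose an increasing sequence of ultrafilters $\cU_\beta$ of the models $W_\beta$, $\beta<\kappa$. At limits extend the union. For odd $\beta$, put $c_\beta$ into $\cU_{\beta+1}$. For even $\beta$, let $e$ enumerate $c_\beta$. For each decreasing sequence $\langle A_n:n\in\w\rangle\in W_\beta$ of members of $\cU_\beta$, put its pseudo-intersection $\bigcup_n(A_n\cap e(n))$ into $\cU_{\beta+1}$. This is possible because $e$ is unbounded over $W_\beta$. Let $\cU=\bigcup_\beta\cU_\beta$.
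\end{proof}

\step{Step 2. The space and its generators}
For $\theta<\lambda$ of cofinality $\w$, fix in $V$ an increasing sequence of successor ordinals $\theta[k]$, $k\in\w$, cofinal in $\theta$. For successor $\theta$, put $\theta[k]=\theta$. Consider the functions $w:\lambda\to[\w]^{<\w}$ whose support $\supp w=\{\theta:w(\theta)\ne\emptyset\}$ is finite and consists of ordinals of these two kinds. Put
$$\theta_w=\theta[\,|w(\theta)|\,]\ \text{ if }\theta\in\supp w,\qquad\theta_w=\theta\ \text{ otherwise}.$$
Let $Z$ be the set of such $w$ that vanish on $[\theta_w,\theta)$ for all $\theta$. Replacing values of $w\in Z$ by $\emptyset$ keeps it in $Z$. Let
$$L^\theta_k=\{w\in Z:|w(\theta)|>k\}.$$

In $W$ we shall list a subbase for a topology on $Z$. Its members are called \emph{generators}, and their finite intersections, including $Z$, are called \emph{basic}. Each generator has a \emph{position} $\theta$, which is a successor or has cofinality $\w$. Positions are treated in increasing order. At a successor $\theta$ we begin by adding:
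\begin{itemize}
\item[(B)] the sets $\{w\in Z:w(\theta)\cap n=s\}$, for $s\sbst n\in\w$;
\item[(I)] for successor $\eta<\theta$ and $m\in\w$, the set $I(\eta,\theta,m)$ of all $w\in Z$ such that for every $n\ge m$, at least one of $w(\eta)$, $w(\theta)$ is disjoint from $[n,f_{\rho(\eta,\theta)}(n)]$.
\end{itemize}
A generator \emph{involves} its position, and $I(\eta,\theta,m)$ also involves $\eta$.

All other generators come in \emph{packets}. A packet is a countable family of generators with a common position $\theta$ and an odd \emph{level} $\gamma<\kappa$. The packets at $\theta$ are added in strictly increasing order of levels. Each packet has a countable set of earlier generators as \emph{parameters}. We require the following.
\begin{itemize}
\item[(P1)] The level $\gamma$ is admissible for $\theta$. The positions involved in the parameters lie in $R(\theta,\gamma)$. The levels of those parameters which come from packets lie in $a_\gamma$.
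\item[(P2)] For a member $g$ of the packet, whether $w\in g$ depends only on $w(\theta)$ and on which parameters contain $w$. If $w\in g$, there is a finite intersection $b$ of parameters with $w\in b$ and $\{v\in b:v(\theta)=w(\theta)\}\sbst g$.
\end{itemize}
Each packet has one of two types.
\begin{itemize}
\item[(R)] Each member $g$ has a \emph{companion} $g^\circ$, a countable union of finite intersections of parameters, such that $w\in g$ and $w(\theta)=\emptyset$ imply $w\in g^\circ$. The members and their companions are computed from the parameters and a real in $W_{a_\gamma}$.
\item[(E)] There is a single member, $G\cap\bigcap_{n\in B\cap c_\gamma}G_n$. Here $G$ and the $G_n$ are parameters, $B\in W_{a_\gamma}$ is a subset of $\w$, and each point of $G$ lies in $G_n$ for all but finitely many $n\in B$.
\end{itemize}
If $\cf\theta=\w$, the first packet at $\theta$ is $\{L^\theta_k:k\in\w\}$. It has type (R) and no parameters, and all its companions are $Z$.

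Formally, the construction takes place in $V$. There we choose indices for the generators, the levels, the indices of the parameters, and $\bC$-names for the reals mentioned above. All assertions about the construction are forced by the trivial condition. Since $\bC$ is ccc, countable data in $W$ have names that mention only countably many indices and Cohen coordinates. By (G1), we can therefore always find arbitrarily large odd levels that meet the requirements.

For a set $\cG$ of generators, $\tau(\cG)$ is the topology it generates. Let $\tau_\zeta$ be generated by all generators with positions below $\zeta$. Call $\cG$ \emph{closed} if it contains the parameters of its members, and the (B)-generators at all positions involved in its (I)-generators. If $\cG$ is closed, then membership in a $\tau(\cG)$-open set depends only on the coordinates involved in members of $\cG$.

The \emph{regular pairs at $\theta$} are the pairs $(L^\theta_k,Z)$, and the pairs $(g,g^\circ)$ from packets of type (R) at $\theta$. A topology in which $g$ and $g^\circ$ are open \emph{respects} $(g,g^\circ)$ if every open set that meets $g\cup g^\circ$ meets $g\cap g^\circ$. The topology reached at some moment of the construction is \emph{sound} if it respects all regular pairs introduced so far. In a sound topology the sets $L^\theta_k$ introduced so far are dense. Moreover, replacing one set at a time, we see that for open $b$ and finitely many regular pairs,
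\begin{equation}\label{swap}
b\cap\bigcap_ig_i\ne\emptyset\iff b\cap\bigcap_ig_i^\circ\ne\emptyset.
\end{equation}
Soundness passes to limit stages, because a basic set mentions only finitely many generators.

\step{Step 3. Preservation of dense sets}
Throughout this step we are at some moment in the treatment of $\theta$. We assume that $\tau_\theta$ is sound, and $\sigma$ denotes the current topology. If $\theta=0$ or $\cf\theta>\w$, then $\sigma=\tau_\theta$.

\begin{lemma}\label{trace}
Let $w\in b\in\sigma$.
\begin{enumerate}
\item Suppose that $b\in\tau(\cG)$, $\cG$ is closed, and $J\sbst\lambda$. There is a finite intersection $q\ni w$ of members of $\cG$ involving only positions in $J$, such that every $v\in q$ that agrees with $w$ outside $J$ lies in $b$.
\item There is a basic $q\in\tau_{\theta_w}$ with $w\in q$ and $\{v\in q:v(\theta)=w(\theta)\}\sbst b$. Every nonempty set in $\tau_{\theta_w}$ contains a point $v$ with $v(\theta)=w(\theta)$.
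\item Suppose that $\varphi(\zeta)<\zeta$ is given for each $\zeta<\theta$ of cofinality $\w$. There is $v\in b$, vanishing above $\theta$, such that $v(\theta)=w(\theta)$ and $\zeta_v>\varphi(\zeta)$ for all these $\zeta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to treat a single generator, by induction on the order of construction. If it involves only positions in $J$, keep it. If it is a packet member with position outside $J$, use (P2) and the induction hypothesis. If it is a (B)- or (I)-generator involving no position in $J$, take $q=Z$. If it is an (I)-generator with exactly one position in $J$, then the fixed finite value at the other position imposes a condition on finitely many bits. So a (B)-generator works.

(2) Coordinates above $\theta$ are irrelevant, and all $v$ with $v(\theta)=w(\theta)$ agree on $[\theta_w,\theta]$. So we can apply (1) with $J=\theta_w$. For the second assertion, take any point of the set, erase its values from $\theta_w$ on, and put $w(\theta)$ at $\theta$.

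(3) Use induction on $\theta$. Take $q$ from (2). If $q=Z$, let $v$ vanish off $\theta$. Otherwise let $\zeta<\theta_w$ be the largest position of a generator occurring in $q$. By soundness, $q$ meets every $L^\zeta_k$. So it contains a point $w'$, with $\zeta_{w'}>\varphi(\zeta)$ if $\cf\zeta=\w$. Apply the induction hypothesis to $w'$ and $q$ at $\zeta$, and put $w(\theta)$ at $\theta$.
\end{proof}

\begin{lemma}\label{transfer}
Let $\cG$ be a set of current generators such that every nonempty set in $\tau(\cG)$ meets every $L^\theta_k$. Then \eqref{swap} holds for all $b\in\tau(\cG)$ and all finite lists of regular pairs at positions below $\theta$ with $g_i^\circ\in\tau(\cG)$. In particular, if $\sigma$ respects the regular pairs at $\theta$, then it is sound.
\end{lemma}
\begin{proof}
If $b\cap\bigcap_ig_i^\circ\ne\emptyset$, choose $w$ in this set with $\theta_w$ above the positions of all the pairs. Take $q$ from Lemma \ref{trace}(2) for $w$ and $b$. Since $\tau_\theta$ is sound, $q\cap\bigcap_ig_i$ is nonempty. It belongs to $\tau_{\theta_w}$, so it contains a point $v$ with $v(\theta)=w(\theta)$. This point is in $b$.

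Conversely, let $w\in b\cap\bigcap_ig_i$. If the position of $g_i$ lies in $[\theta_w,\theta)$, then $w$ vanishes there, so $w\in g_i^\circ$. Intersect $b$ with these sets $g_i^\circ$, and take $q$ from Lemma \ref{trace}(2) for the intersection. The remaining pairs lie in $\tau_{\theta_w}$, and we finish as before.

For the last assertion, apply the equivalence to $b\cap g$ and to $b\cap g^\circ$.
\end{proof}

Let $\cG(J,T)$ consist of the current (B)- and (I)-generators involving only positions in $J$, and the members of the current packets with position in $J$ and level in $T$. For a frame for $\theta$, put
$$\cG_\beta=\cG(J_\beta,T_\beta),\qquad\cG'_\beta=\cG(J_{\beta+1},T_\beta).$$
Let $\cG''_\beta$ be $\cG'_\beta$ together with the members of the packets of type (R), level $\beta$ and position in $J_{\beta+1}$. Then $\cG_\beta\sbst\cG'_\beta\sbst\cG''_\beta\sbst\cG_{\beta+1}$, and every current generator lies in some $\cG_\beta$.

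By (P1) and Lemma \ref{frames}(2), these families are closed. Furthermore,
\begin{equation}\label{model}
\cG_\beta,\ \cG'_\beta,\ \cG''_\beta\in W_{T_\beta}\quad\text{as indexed families.}
\end{equation}
Indeed, an (I)-generator in one of them uses $f_\gamma$ with $\gamma\in T_{\beta+1}$, by Lemma \ref{frames}(1), and then $a_\gamma\sbst T_\beta$. A packet in one of them uses only its parameters and Cohen reals indexed in $T_\beta$. So the recursive definitions can be carried out in $W_{T_\beta}$.

The next lemma is the core of the proof.

\begin{lemma}\label{key}
Fix a frame for $\theta$ and $\beta_0<\kappa$. Assume one of the following.
\begin{itemize}
\item[(i)] $\sigma$ is sound.
\item[(ii)] The sets $L^\theta_k$ are open and dense in $\tau(\cG_{\beta_0})$, and all current packets of type \textup{(R)} at $\theta$ are contained in $\cG_{\beta_0}$.
\end{itemize}
If $D\in W_{T_{\beta_0}\cup\Ev}$ is open and dense in $\tau(\cG_{\beta_0})$, then $D$ is dense in $\sigma$.
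\end{lemma}
\begin{proof}
We prove by induction on $\beta\ge\beta_0$, for all such $D$ at once, that $D$ is dense in $\tau(\cG_\beta)$. In case (ii) this includes the sets $D=L^\theta_k$. Limit stages are immediate. We pass from $\beta$ to $\beta+1$ in three moves.

\smallskip\noindent\emph{From $\cG_\beta$ to $\cG'_\beta$.}
Let $b\in\tau(\cG'_\beta)$ be nonempty. Write $J=J_\beta$, and let $Y$ be the set of positions outside $J$ that are involved in members of $\cG'_\beta$. Note that $\theta\in J$. If $\zeta\in Y$ has cofinality $\w$, then it carries a packet with level in $T_\beta$. By (P1) and Lemma \ref{frames}(3), $\sup(J\cap\zeta)<\zeta$. So Lemma \ref{trace}(3) gives $w\in b$ such that
$$[\zeta_w,\zeta)\cap J=\emptyset\quad\text{for all }\zeta\in Y.$$
We may assume that $w$ vanishes outside $J\cup Y$. Take $q$ from Lemma \ref{trace}(1) for $w$, $b$, $\cG'_\beta$ and $J$. Then $q\in\tau(\cG_\beta)$, so $q\cap D\ne\emptyset$.

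Let $F$ be the finite set $\supp w\sm J$. There is $v\in q\cap D$ such that
$$[\zeta_v,\zeta)\cap F=\emptyset\quad\text{for all }\zeta\in J.$$
To see this, first arrange it for $\zeta=\theta$. If some generator has position $\theta$, then $q\cap D$ meets every $L^\theta_k$, by (i) or by the induction hypothesis. If none does, take $v(\theta)=\emptyset$. Then apply Lemma \ref{trace}(3).

Let $u$ agree with $v$ on $J$ and with $w$ outside $J$. The two displayed conditions show that $u\in Z$. The set $q\cap D$ depends only on coordinates in $J$, so $u\in q\cap D$. By the choice of $q$, we have $u\in b\cap D$.

\smallskip\noindent\emph{From $\cG'_\beta$ to $\cG''_\beta$.}
Consider a nonempty set $b\cap\bigcap_ig_i$, where $b\in\tau(\cG'_\beta)$ and the $g_i$ are finitely many new generators. Their companions lie in $\tau(\cG'_\beta)$. The equivalence \eqref{swap} holds for these pairs and all sets in $\tau(\cG'_\beta)$. In case (i) this is soundness. In case (ii) the $g_i$ have positions below $\theta$, and Lemma \ref{transfer} applies by the first move. Thus $b\cap\bigcap_ig_i^\circ$ is nonempty, and so it meets $D$. Applying \eqref{swap} to $b\cap D$, we see that $b\cap\bigcap_ig_i$ meets $D$.

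\smallskip\noindent\emph{From $\cG''_\beta$ to $\cG_{\beta+1}$.}
There is nothing to add unless $\beta$ is odd and $\beta\notin S$. Let $b$ be basic for $\cG''_\beta$, and suppose that $b\cap\bigcap_{i<r}E_i\ne\emptyset$, where
$$E_i=G^i\cap\bigcap_{n\in B_i\cap c_\beta}G^i_n$$
are new generators. By \eqref{model}, the sets $b$, $D$, $G^i$, $B_i$ and the sequences $\langle G^i_n:n\in\w\rangle$ belong to $W_{\kappa\sm\{\beta\}}$. The real $c_\beta$ is Cohen over this model. For finite $s\sbst\w$, let
$$b_s=b\cap\bigcap_{i<r}\Bigl(G^i\cap\bigcap_{n\in B_i\cap s}G^i_n\Bigr)\in\tau(\cG''_\beta).$$
View a Cohen condition as a pair $(s,m)$ with $s\sbst m$. Call it \emph{good} if either $b_s=\emptyset$, or some $v\in b_s\cap D$ lies in $G^i_n$ for all $i<r$ and all $n\in B_i\sm m$.

Good conditions are dense. If $b_s\ne\emptyset$, choose $v\in b_s\cap D$; by (E), it is enough to increase $m$ and leave $s$ unchanged. Hence $(c_\beta\cap m,m)$ is good for some $m$. The set $b_{c_\beta\cap m}$ contains $b\cap\bigcap_iE_i$, so it is not empty. The witness $v$ lies in $D\cap b\cap\bigcap_iE_i$.
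\end{proof}

\begin{lemma}\label{ccc}
If $\sigma$ is sound, then it is ccc.
\end{lemma}
\begin{proof}
Identify basic sets with \emph{terms}, that is, finite sets of indices of generators. Let $\dot\cA$ name a maximal disjoint family of nonempty basic sets. In $V$, take a countable $N\prec H(\chi)$ containing $\dot\cA$ and the construction so far, and let $(K,S)$ be the resulting frame. The generators with indices in $N$ are exactly those of $\cG_0=\cG(K,S)$.

Let $D$ be the union of the members of $\cA$ whose terms lie in $N$. Since $\bC$ is ccc, the statement $t\in\dot\cA$, for a term $t\in N$, is decided by a maximal antichain contained in $N$. With \eqref{model}, this gives $D\in W_S$. Likewise, for each term $t\in N$, the model $N$ contains a countable set of terms such that it is forced that $t$, if nonempty, meets a member of $\dot\cA$ from this set. So $D$ is open and dense in $\tau(\cG_0)$. By Lemma \ref{key}(i), it is dense in $\sigma$. Hence all terms of $\cA$ lie in $N$.
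\end{proof}

\step{Step 4. The construction}
To force with a topology means to force with its nonempty basic sets, ordered by inclusion. A \emph{task} consists of a nonempty basic set $p$ and open sets $O^0_n,O^1_n$, $n\in\w$, such that $O^0_n\cap O^1_n=\emptyset$ and $O^0_n\cup O^1_n$ is dense. A \emph{solution} is a nonempty open $E\sbst p$ for which there are $i<2$ and $A\in\cU$ with $E\cap O^{1-i}_n=\emptyset$ for all $n\in A$. The forcing \emph{preserves} $\cU$, meaning that $\cU$ generates an ultrafilter in the extension, exactly when every task has a solution. In a ccc topology it suffices to solve the \emph{countable} tasks, in which each $O^i_n$ is a countable union of basic sets.

\begin{lemma}\label{construction}
The packets can be chosen so that for every $\theta<\lambda$, the topology $\tau_{\theta+1}$ is sound and ccc, and preserves $\cU$.
\end{lemma}
\begin{proof}
Use induction on $\theta$. By Lemma \ref{ccc}, soundness implies ccc at every moment. The case $\theta=0$ is trivial. If $\cf\theta>\w$, then $\tau_{\theta+1}=\tau_\theta$ is sound, and each countable task is already a task for some $\tau_{\zeta+1}$ with $\zeta<\theta$.

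\smallskip\noindent\emph{The first generators at $\theta$.}
If $\theta$ is a successor, add the (B)- and (I)-generators. For the frame $(\{\theta\},\emptyset)$, the family $\cG_0$ consists of the (B)-generators at $\theta$, and the sets $L^\theta_k$ are open and dense in $\tau(\cG_0)$. By Lemma \ref{key}(ii), they are dense in the current topology.

If $\cf\theta=\w$, add the packet $\{L^\theta_k:k\in\w\}$. These sets are dense, because a basic set of $\tau_\theta$ depends only on coordinates below some $\theta[k]$. In both cases the current topology is sound, by Lemma \ref{transfer}.

There are $\kappa$ nice names for countable tasks with positions at most $\theta$. Treat them in $\kappa$ rounds, each name at some time after all the indices it mentions have appeared. Where a name does not denote a task for the current topology, replace it by a trivial task. Each round adds two packets and keeps the topology sound. Let $\sigma$ be the current topology, and let $p,\langle O^0_n,O^1_n:n\in\w\rangle$ be the task.

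\smallskip\noindent\emph{The packet of type \textup{(R)}.}
For nonempty finite $s\sbst\w$, let $Z_s=\{w\in Z:w(\theta)=s\}$ and $\xi=\theta[\,|s|\,]$. If $H$ is generic for $\tau_\xi$, then the family
$$\cF=\{b\in\sigma:q\cap Z_s\sbst b\text{ for some }q\in H\}$$
is centered. Since the sets $O^0_n\cup O^1_n$ are dense, we can recursively choose $i(n)<2$ in $W[H]$ so that $\cF\cup\{O^{i(n)}_n:n\in\w\}$ is centered.

The ordinal $\xi$ is a successor, so $\tau_\xi$ is ccc and preserves $\cU$. Hence there is a countable maximal disjoint family of nonempty basic sets $q_{s,j}\in\tau_\xi$, with sets $A_{s,j}\in\cU$ and bits $i_{s,j}$, such that $q_{s,j}$ forces $i(n)=i_{s,j}$ for all $n\in A_{s,j}$. Put $p_{s,j}=q_{s,j}\cap Z_s$. These sets are pairwise disjoint. Their union is $\sigma$-dense, by the density of $L^\theta_0$ and Lemma \ref{trace}(2).

If $b\in\sigma$ meets $p_{s,j}$, then by Lemma \ref{trace}(2), some condition below $q_{s,j}$ forces $b\in\cF$. Therefore
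\begin{equation}\label{limit}
b\cap p_{s,j}\ne\emptyset\ \Longrightarrow\ b\cap\bigcap_{n\in F}O^{i_{s,j}}_n\ne\emptyset\quad\text{for all finite }F\sbst A_{s,j}.
\end{equation}

Choose $i<2$ and a nonempty basic $q\sbst p$ in which $\bigcup\{p_{s,j}:i_{s,j}=i\}$ is dense. Keep only the triples with $i_{s,j}=i$, and reindex them as $(p_j,q_j,A_j)$. The new packet has the following members and companions:
$$G=q\cap\bigcup_jp_j,\quad G^\circ=q;\qquad G_n=O^i_n\cup\bigcup\{p_j:n\in A_j\},\quad G_n^\circ=O^i_n.$$
Its parameters are the generators that may occur in $q$, the $q_j$ and the $O^i_n$. Conditions (P2) and (R) are clear, and we choose a new level satisfying (P1).

We claim that \eqref{swap} holds for $b\in\sigma$ and any finitely many of the new pairs. If $b\cap\bigcap_{n\in F}G_n$ contains a point $w$, let $F_0=\{n\in F:w\in O^i_n\}$. If $F_0\ne F$, then $w$ lies in a unique $p_j$, and $F\sm F_0\sbst A_j$. Apply \eqref{limit} to $b\cap\bigcap_{n\in F_0}O^i_n$ to get $b\cap\bigcap_{n\in F}O^i_n\ne\emptyset$. The converse holds because $O^i_n\sbst G_n$. The set $G$ can be included in the list, since it is a $\sigma$-dense subset of $q$. This proves the claim.

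By the claim, whether a new basic set is empty can be tested after replacing the new generators by their companions. It follows that the new topology respects both the old and the new regular pairs.

\smallskip\noindent\emph{The packet of type \textup{(E)}.}
Fix $j_0$ with $p_{j_0}\cap q\ne\emptyset$. Since $\cU$ is a P-point, there is $B\in\cU$ such that $B\sbst A_{j_0}$ and $B\sbst^*A_j$ for all $j$. The parameters of the new packet are the members and the parameters of the preceding one. Choose a new odd level $\beta$ satisfying (P1), with $B\in W_{a_\beta}$, and add
$$E=G\cap\bigcap_{n\in B\cap c_\beta}G_n.$$
Condition (E) is clear. For (P2), if $w\in E\cap p_j$, use the finite intersection $q\cap q_j\cap\bigcap\{G_n:n\in(B\cap c_\beta)\sm A_j\}$.

The set $E$ solves the task. Indeed, $p_{j_0}\cap q\sbst E\sbst p$ and $B\cap c_\beta\in\cU$. Also $G_n\cap O^{1-i}_n=\emptyset$ for all $n$, by \eqref{limit} applied to $b=O^{1-i}_n$.

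To check soundness, use the frame $(\{\theta\},\emptyset)$ with $\beta_0=\beta$. The family $\cG_\beta$ contains all earlier packets at $\theta$, and it does not contain $E$. So $\tau(\cG_\beta)$ respects every regular pair $(g,g^\circ)$ at $\theta$. Taking the closure in $\tau(\cG_\beta)$, the set
$$D=(g\cap g^\circ)\cup\bigl(Z\sm\overline{g\cup g^\circ}\bigr)$$
is open and dense in that topology, and it belongs to $W_\beta$. By Lemma \ref{key}(ii), $D$ is dense in the new topology, which therefore respects $(g,g^\circ)$. By Lemma \ref{transfer}, the new topology is sound.

After $\kappa$ rounds, $\tau_{\theta+1}$ is sound, and hence ccc. Each of its countable tasks was a task for the coarser topology of the round in which its name was treated. So it has a solution.
\end{proof}

\step{Step 5. The extension satisfies $\NCF$}
Let $\bQ\in W$ be the forcing given by $\tau_\lambda$, and let $H$ be $\bQ$-generic over $W$. Any $\aleph_1$ basic sets lie in some $\tau_{\theta+1}$. So $\bQ$ is ccc and preserves $\cU$. Let $\bar\cU$ be the ultrafilter generated by $\cU$ in $W[H]$. For successor $\theta$, the (B)-generators in $H$ determine a set $x_\theta\sbst\w$. It is infinite, because the sets $L^\theta_k$ are dense.

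\begin{lemma}\label{reduction}
Let $q\in\bQ$, and let $\zeta<\lambda$ be a successor or have uncountable cofinality. There is a nonempty basic $r\in\tau_\zeta$ such that every nonempty $\tau_\zeta$-open subset of $r$ meets $q$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{trace}(3), at a position of uncountable cofinality above $\zeta$ and above the positions in $q$. We get $w\in q$ such that $\theta_w\ge\zeta$ for all $\theta\ge\zeta$. Take $r$ from Lemma \ref{trace}(1) with $J=\zeta$. For every $v\in r$, the function that agrees with $v$ below $\zeta$ and with $w$ from $\zeta$ on belongs to $Z$. It lies in $q$, and in every $\tau_\zeta$-open set containing $v$.
\end{proof}

\begin{lemma}\label{bound}
For every ultrafilter $\cV\in W[H]$ there is a successor $\theta$ such that
$$\{n:x_\theta\cap[n,f(n)]=\emptyset\}\in\cV\quad\text{for all }f\in\w^\w\cap W.$$
\end{lemma}
\begin{proof}
Work in $W$, and suppose that $q$ forces $\dot\cV$ to be a counterexample. For each $\zeta<\lambda$ of cofinality $\kappa$, choose $q_\zeta\sbst q$ and $f^\zeta\in\w^\w$ such that $q_\zeta$ forces
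$$Y_\zeta=\{n:x_{\zeta+1}\cap[n,f^\zeta(n)]\ne\emptyset\}\in\dot\cV.$$
Let $r_\zeta\in\tau_\zeta$ be given by Lemma \ref{reduction} for $q_\zeta$. Each $\tau_\xi$, $\xi<\lambda$, has at most $\kappa$ basic sets, and $\fc=\kappa$ in $W$. By Fodor's lemma, there is a set $T$ of size $\lambda$ on which $r_\zeta=r$ and $f^\zeta=f$ are constant. Thin $T$ so that $q_\zeta\in\tau_{\zeta'}$ whenever $\zeta<\zeta'$ are in $T$. For such $\zeta<\zeta'$, the set $q_\zeta\cap r$ is a nonempty $\tau_{\zeta'}$-open subset of $r$, so it meets $q_{\zeta'}$.

Since $|\bC|=\kappa$, the set $T$ has a subset of size $\lambda$ in $V$. By (G2), there are $\zeta<\zeta'$ in $T$ with $f_{\rho(\zeta+1,\zeta'+1)}=f$. Take $w\in q_\zeta\cap q_{\zeta'}$, and take $m$ above all elements of $w(\zeta+1)$. Then
$$q_\zeta\cap q_{\zeta'}\cap I(\zeta+1,\zeta'+1,m)$$
contains $w$, so it is a condition. It forces that $Y_\zeta\cap Y_{\zeta'}$ is both a member of $\dot\cV$ and a subset of $m$, a contradiction.
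\end{proof}

Let $\cV\in W[H]$ be an ultrafilter. Take $\theta$ from Lemma \ref{bound}, and put $g(n)=\min(x_\theta\sm n)$. For $A\in\cU$, the function $n\mapsto\min(A\sm n)$ belongs to $W$. Therefore
$$\{n:A\cap[n,g(n))\ne\emptyset\}\in\cV.$$
Partition $\w$ into consecutive finite intervals $I_k$ such that $g(n)\le\max I_{k+1}$ for all $n\in I_k$. Choose $e<2$ with $\bigcup_kI_{2k+e}\in\cV$. Let $h$ take the value $k$ on $I_{2k+e}\cup I_{2k+e+1}$, and the value $0$ on $I_0$. For each $A\in\cU$ we have $\{n:h(n)\in h[A]\}\in\cV$. Thus $h(\bar\cU)\sbst h(\cV)$, and these ultrafilters are equal. So every ultrafilter is nearly coherent with $\bar\cU$, and $\NCF$ holds by Theorem \ref{known}(1).

\step{Step 6. The cardinal characteristics}
We show that for every real $y\in W[H]$, all but countably many of the reals $c_\beta$, $\beta\in\Ev$, are Cohen over $V[y]$.

The real $y$ has a $\bQ$-name made of countable antichains in some $\tau_{\theta+1}$. Take a frame $(K,S)$ for $\theta$, from a model $N$ containing the construction and a $\bC$-name for this name. Let $\bQ_0\in W_S$ consist of the nonempty basic sets of $\cG(K,S)$, and let $H_0=H\cap\bQ_0$. As in the proof of Lemma \ref{ccc}, the name for $y$ belongs to $W_S$ and uses only terms from $N$. So $y\in W_S[H_0]$.

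If a dense subset of $\bQ_0$ belongs to $W_{S\cup\Ev}$, then its union is dense in $\tau_{\theta+1}$ by Lemma \ref{key}(i), and hence in $\tau_\lambda$ by Lemma \ref{reduction}. Thus $H_0$ is $\bQ_0$-generic over $W_{S\cup\Ev}$. By the product lemma, $c_\beta$ is Cohen over $W_S[H_0]$ for every even $\beta\notin S$.

It follows that $\{c_\beta:\beta\in\Ev\}$ is a set of size $\kappa$ that has countable intersection with every meager set. Hence $\nonM=\aleph_1$ and $\covM\ge\kappa$. Since $\cU$ has size $\kappa$ and generates an ultrafilter, $\covM=\fu=\kappa$. By Theorem \ref{known}(3), $\fd>\kappa$. Finally, $\bQ$ is ccc and has size at most $\lambda$, and $\lambda^{\aleph_0}=\lambda$ in $W$. So $\fd=\fc=\lambda$.
\end{proof}

\begin{corollary}
For every regular uncountable $\kappa$, it is consistent (in the sense of Theorem \ref{main}) that $\covM=\kappa$, $\fc=\kappa^+$, the class $\Dfin$ is closed under finite unions, and $\ufin(\Gamma,\Omega)=\sfin(\Gamma,\Omega)$ is preserved by unions of fewer than $\fc$ sets.
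\end{corollary}
\begin{proof}
Combine Theorems \ref{known}(2), \ref{positive} and \ref{main}.
\end{proof}

\begin{rem}
1. The other consequences of $\NCF$ are now also consistent with arbitrarily large $\covM$ and $\fu$. For example, in our models there are no Q-points \cite{B86}, and the Stone--\v{C}ech remainder of the half-line has only one composant \cite{B87}.\\
2. The equality $\fd=\fu^+$ comes from the function $\rho$, and the proof does not give a larger gap. We have not determined whether $\sone(\Gamma,\Omega)$ and $\sfin(\Omega,\Omega)$, the other two properties asked about in \cite{BST}, are additive in these models.
\end{rem}

\end{document}
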